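\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\fl}[1]{\lfloor#1\rfloor}
\numberwithin{equation}{section}

\begin{document}

\title[Malnormal Subgroups and Groups of Odd Order]{Malnormal Subgroups of Free Groups are Separable in Finite Groups of Odd Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely generated malnormal subgroup of a free group is closed in the topology defined by the finite quotients of order $3^a7^b$. This solves the malnormal case of the problem of Herwig and Lascar on the pro-odd topology.
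\end{abstract}

\maketitle

\section{Statement of the Main Results}

\noindent
A subgroup $H$ of a group $G$ is \emph{malnormal} if $H\cap gHg^{-1}=\{1\}$ for all $g\in G\setminus H$. Given a set $\pi$ of primes, a \emph{$\pi$-group} is a finite group whose order has all its prime factors in $\pi$. The kernels of the morphisms from $G$ to $\pi$-groups form a neighborhood basis of $1$ for the \emph{pro-$\pi$ topology} of $G$. Thus $H$ is closed in this topology if for each $g\notin H$ there is a morphism $\alpha$ to a $\pi$-group with $\alpha(g)\notin\alpha(H)$. When $\pi$ consists of all odd primes we speak of the \emph{pro-odd} topology. The \emph{pro-solvable} topology is defined in the same way from the finite solvable groups.

Questions about these topologies are extension problems. For example, an HNN extension of a finite $p$-group is residually $p$ exactly when the given partial automorphism extends to an automorphism of $p$-power order of a larger finite $p$-group. Criteria for this were found by Chatzidakis \cite{Ch94} and by Aschenbrenner and Friedl \cite{AF11}, following Higman's work on amalgams \cite{Hi64}. Similarly, a finitely generated subgroup of a free group is described by finitely many partial permutations of a finite set \cite{St83}, and it is pro-$\pi$ closed exactly when these extend to permutations of a larger finite set which generate a $\pi$-group.

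If all primes are allowed, such an extension always exists; this is M.~Hall's theorem \cite{Ha49}. If only one prime is allowed, then the closure of a finitely generated subgroup can be computed \cite{RZ94,MSW01}. Much less is known between these extremes, where central filtrations are no longer available. The best known problem here comes from an attempt to carry Hrushovski's extension theorem for graphs \cite{Hr92} over to tournaments.

\begin{theorem}[Herwig and Lascar \cite{HL00}]\label{thm:HL}
The following statements are equivalent:
\begin{enumerate}
\item every finite tournament $T$ embeds into a finite tournament $T^*$ such that each partial automorphism of $T$ extends to an automorphism of $T^*$;
\item a finitely generated subgroup $H$ of a free group $F$ is closed in the pro-odd topology provided that, for all $g\in F$, $g^2\in H$ implies $g\in H$.
\end{enumerate}
\end{theorem}

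Herwig and Lascar asked whether these statements hold. Huang, Pawliuk, Sabok and Wise \cite{HPSW19} disproved a generalization to hypertournaments, and established the extension property for families of partial automorphisms with pairwise disjoint domains and pairwise disjoint ranges.

Malnormal subgroups satisfy the hypothesis in (2). Our main theorem proves (2) for all of them, and shows that two primes suffice.

\begin{theorem}\label{thm:main}
Let $H$ be a finitely generated malnormal subgroup of a free group $F$, and let $g\in F\setminus H$. Then there is a morphism $\alpha$ from $F$ to a group of order $3^a7^b$ such that $\alpha(g)\notin\alpha(H)$. In particular, $H$ is closed in the pro-odd and in the pro-solvable topology of $F$.
\end{theorem}

There is no restriction on the rank of $H$, and no genericity or small cancellation hypothesis. The number of primes cannot be lowered: in Section~\ref{sec:examples} we give a proper malnormal subgroup which surjects onto every nilpotent quotient of $F$.

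We record three consequences. The first is an odd order version of Hall's theorem on free factors.

\begin{corollary}\label{cor:hall}
Let $F$ and $H$ be as in Theorem~\ref{thm:main}. Then $H$ is a free factor of a finite-index subgroup $U$ of $F$ such that $F$ acts on $F/U$ through a $\{3,7\}$-group.
\end{corollary}

\begin{corollary}\label{cor:hnn}
Let $F$ and $H$ be as in Theorem~\ref{thm:main}. Then the HNN extension $F^*=\langle F,t\mid t^{-1}ht=h,\ h\in H\rangle$ and the double $F*_HF$ are residually $\{3,7\}$-groups. In particular, they are residually finite solvable.
\end{corollary}

\begin{corollary}\label{cor:tournament}
Let $\varphi_1,\dots,\varphi_d$ be partial automorphisms of a finite tournament $T$. Suppose that no non-empty reduced word in the $\varphi_i^{\pm1}$ fixes two distinct vertices. Then $T$ embeds into a finite tournament $T^*$ such that the $\varphi_i$ extend to automorphisms of $T^*$ which generate a $\{3,7\}$-group.
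\end{corollary}

We do not settle the problem of Herwig and Lascar in full. Our proof needs malnormality, in Lemma~\ref{lem:ties} and Proposition~\ref{prop:thin}.

Here is an outline of the proof. We view the cosets of $H$ as subtrees of the Cayley tree, called strands, and look for a non-constant coloring of the strands which is invariant under an open subgroup. We first find a coloring which is allowed to change along a strand at a very sparse set of edges. We then show by induction on $j$ that such changes can be avoided on all edges lying in at most $j$ strands. In the inductive step the hypothesis is applied many times, so as to merge most strands into a common background. What is left can be colored with the help of the non-abelian group of order $21$.

\subsection*{Conventions}
Free groups have finite rank, and groups act on the left. From now on $\pi=\{3,7\}$, and topological terms refer to the pro-$\pi$ topology. The parameters $N,M,L,c,k,n,s,t$ in Sections~\ref{sec:prelim} and~\ref{sec:proof} are positive integers.

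\section{Preliminaries on Systems of Subtrees}\label{sec:prelim}

\noindent
Let $F$ be a free group and $\T$ its Cayley tree with respect to a basis. The vertex set of $\T$ is $F$, and we identify a subtree with its set of vertices. Paths have no backtracking. The \emph{hull} of a non-empty set $A$ of vertices is the smallest subtree containing it, and $B_r(A)$ is the set of vertices at distance at most $r$ from $A$.

An object on which an open subgroup of $F$ acts is called \emph{periodic} if it is invariant under some open subgroup. We use the following facts without further comment.
\begin{itemize}
\item The kernel of a morphism from an open subgroup to a $\pi$-group is open.
\item For each $r$ there is an open normal subgroup whose non-trivial elements move every vertex by more than $r$. This holds because $F$ is residually $3$.
\item A non-empty finite set of vertices has trivial stabilizer. So if a choice has to be made for each member of a periodic family of such sets, subject to periodic conditions, then the choices can be made periodically.
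\end{itemize}

\subsection{Sparse sets}
The \emph{$s$-components} of a set $A$ of vertices are the classes of the equivalence relation on $A$ generated by being at distance at most $s$. The $1$-components are simply called components. We say that $A$ is \emph{$s$-finite} if its $s$-components are finite, and \emph{$(M,s)$-sparse} if each of them has at most $M$ elements. If $A$ is periodic and $s$-finite, then its $s$-components have bounded diameter. If $A$ is $(s+2r)$-finite, then $B_r(A)$ is $s$-finite. The next observation is familiar from the union theorems for asymptotic dimension \cite{BD01}.

\begin{lemma}\label{lem:union}
If the $s$-components of $A$ have diameter at most $a$, and $A'$ is $(a+2s)$-finite, then $A\cup A'$ is $s$-finite.
\end{lemma}

\begin{proof}
In a sequence in $A\cup A'$ with steps of length at most $s$, successive terms from $A'$ are at distance at most $a+2s$. Hence an $s$-component of $A\cup A'$ is either an $s$-component of $A$, or lies within distance $a+s$ of one $(a+2s)$-component of $A'$.
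\end{proof}

\subsection{Systems}
We fix $N$ for the rest of this section. A \emph{$c$-system} is a set $\cL$ with an action of an open subgroup of $F$, together with an equivariant map assigning a subtree of $\T$ to each $\ell\in\cL$, subject to the two conditions below. We call the elements of $\cL$ \emph{strands} and treat them as subtrees, although distinct strands may have the same underlying subtree.
\begin{itemize}
\item Every vertex lies in at most $N$ strands.
\item No path with more than $c$ vertices lies in two distinct strands.
\end{itemize}

A \emph{flag} at a vertex $x$ is a pair $(\ell,x)$ with $x\in\ell\in\cL$. A \emph{portion} of $\cL$ is a periodic set $R$ of flags. We say that $R$ \emph{breaks} $\ell$ at an edge $xy$ of $\ell$ if exactly one of $(\ell,x)$ and $(\ell,y)$ belongs to $R$. Such an edge is a \emph{boundary edge} of $R$, and $\partial R$ denotes the set of endpoints of boundary edges. The \emph{pieces} of $R$ are the components of the sets $\{x:(\ell,x)\in R\}$, each labeled by its strand $\ell$. They again form a $c$-system.

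A \emph{cluster} is a non-empty finite set of flags belonging to pairwise distinct strands. Its hull is the hull of the vertices of these flags.

\begin{lemma}\label{lem:private}
Consider finitely many clusters such that every vertex lies in the hulls of at most $t$ of them. Then we can choose $\fl{\abs{C}/2Nt}$ of the strands of each cluster $C$ in such a way that no strand is chosen twice.
\end{lemma}

\begin{proof}
Fix a root of $\T$, and call the vertex of a subtree nearest to the root its \emph{top}. Call a strand of $C$ \emph{eligible} for $C$ if its top lies in the hull of $C$. The other strands of $C$ contain the top of that hull, so there are at most $N$ of them. We may ignore clusters with $\abs{C}<2Nt$, and each remaining cluster has at least $\abs{C}/2$ eligible strands. A strand is eligible for at most $t$ clusters. Now apply the marriage theorem.
\end{proof}

We refer to the chosen strands as the \emph{private} strands of $C$.

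Let $A$ be a periodic set of vertices. Consider the equivalence relation on $\cL$ generated by having a common vertex in $A$, and call its classes \emph{$A$-classes}. The union of the strands in an $A$-class is a subtree. The following lemma is in the spirit of the combination theorems for quasiconvex subgroups, such as \cite{Gi99}.

\begin{lemma}\label{lem:ties}
Let $\cL$ be a $c$-system, let $A$ be periodic and $(M,L)$-sparse with $L\geq 2Mc$, and let $Y$ be a subtree. Put $c'=(MN)^2c$.
\begin{enumerate}
\item If two distinct strands in the same $A$-class meet $Y$, then each of them meets $A\cap B_{Mc}(Y)$.
\item If $Y$ has diameter at most $L-2Mc$, then at most $MN$ strands in each $A$-class meet $Y$.
\item If $L\geq c'+2Mc$, then the $A$-classes form a $c'$-system.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), join the two strands by a shortest sequence $\ell_0,a_1,\ell_1,\dots,a_r,\ell_r$ with $a_i\in A\cap\ell_{i-1}\cap\ell_i$. The $\ell_i$ are distinct, and so are the $a_i$. Choose $a_i$ as far from $Y$ as possible. It suffices to show that its distance from $Y$ is at most $Mc$.

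Suppose not, and let $y_0=a_i,y_1,\dots,y_{Mc}$ be the first vertices on the path from $a_i$ to $Y$. Let $Y_h$ be the set of vertices whose path to $Y$ passes through $y_h$; it is disjoint from $Y$. Let $I_h=[u,v]$ be the largest interval of indices containing $i$ with $a_u,\dots,a_v\in Y_h$. The distinct strands $\ell_{u-1}$ and $\ell_v$ meet both $Y_h$ and its complement, so both contain $y_h$.

The intervals $I_h$ increase with $h$. By the choice of $a_i$, the vertices indexed by $I_{Mc}$ lie within distance $Mc$ of $y_{Mc}$, so there are at most $M$ of them. Hence at most $M$ different intervals occur, and one of them occurs for more than $c$ consecutive values of $h$. This contradicts the definition of a $c$-system.

In the situation of (2) the set $A\cap B_{Mc}(Y)$ has at most $M$ elements, so (2) follows from (1). For (3), suppose that a path with $c'+1$ vertices lies in two distinct $A$-classes. By (2) it is covered by at most $(MN)^2$ intersections of two distinct strands. Each of these contains at most $c$ of its vertices, a contradiction.
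\end{proof}

Finally, we need a way of making locally defined colorings consistent.

\begin{lemma}\label{lem:gauge}
Let a finite group $W$ act on a set $\Omega$. Let $f$ be a periodic map from the flags of a system to $\Omega$, and let $D$ be a periodic set of edges. Suppose that for each edge $xy\notin D$ there is a $w\in W$ with $f(\ell,x)=wf(\ell,y)$ for all strands $\ell$ containing $xy$. Then there are an open subgroup $K$, a morphism $\rho\colon K\to W$ and a map $u\colon F\to W$ with $u(\gamma x)=\rho(\gamma)u(x)$ for $\gamma\in K$, such that
\begin{enumerate}
\item $u(x)f(\ell,x)=u(y)f(\ell,y)$ whenever $\ell$ contains an edge $xy\notin D$;
\item $u(x)=u(y)$ for each edge $xy$ with $f(\ell,x)=f(\ell,y)$ for all $\ell$ containing it.
\end{enumerate}
If $W$ is a $\pi$-group, then $u$ is periodic.
\end{lemma}

\begin{proof}
Choose elements $w_{xy}=w_{yx}^{-1}$ as in the hypothesis, invariantly under an open subgroup $K$. Take $w_{xy}=1$ for the edges in $D$ and for those in (2). Since $\T$ is a tree, there is a map $u$ with $u(y)=u(x)w_{xy}$ for all edges. For $\gamma\in K$ the element $\rho(\gamma)=u(\gamma x)u(x)^{-1}$ does not depend on $x$, and $\rho$ is a morphism. The map $u$ is invariant under the kernel of $\rho$.
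\end{proof}

\section{Proofs of the Corollaries}

\noindent
In this section we assume Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
Let $\T_H$ be an $H$-invariant subtree of $\T$ such that $H\backslash\T_H$ is finite. Since $H$ is closed, there is an open normal subgroup $K$ such that the vertices of this graph stay distinct modulo $U=KH$. Then $H\backslash\T_H$ is a subgraph of $U\backslash\T$, so $H$ is a free factor of $U$; cf.~\cite{St83}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hnn}]
The double is the subgroup $\langle F,t^{-1}Ft\rangle$ of $F^*$, so we only treat $F^*$. Write a given non-trivial element of $F^*$ in reduced form. Choose a morphism $\alpha$ from $F$ onto a $\pi$-group $P$ such that the non-trivial syllables from $F$ stay non-trivial, and those outside $H$ stay outside $\alpha(H)$. By Britton's lemma our element survives in
\[P^*=\langle P,t\mid t^{-1}ht=h,\ h\in\alpha(H)\rangle.\]
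The kernel of the retraction $P^*\to P$ with $t\mapsto 1$ is free of finite rank. Its characteristic subgroups of $3$-power index intersect trivially, so $P^*$ is residually a $\pi$-group.
\end{proof}

For the last corollary we follow \cite{HL00} and use a theorem of Ribes and Zalesskii \cite{RZ94}: in the pro-$\pi$ topology of a free group, a product of finitely many finitely generated closed subgroups is closed.

\begin{proof}[Proof of Corollary~\ref{cor:tournament}]
Let $F$ be free on $\varphi_1,\dots,\varphi_d$. The $\varphi_i$ define a finite labeled graph with vertex set $T$. Attaching trees, we complete it to the Schreier graph of an $F$-set $X\supseteq T$. A reduced path between two vertices of $T$ stays in $T$, and so does a non-trivial cyclically reduced loop. By the hypothesis, no non-trivial element of $F$ fixes two points of $X$. So the stabilizers $H_v$ of the vertices $v\in T$ are finitely generated and malnormal, hence closed.

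Let $u\to v$ and $u'\to v'$ be arcs of $T$. No $g\in F$ satisfies both $gu=v'$ and $gv=u'$, since $g$ would give a partial automorphism of $T$ reversing an arc. The solution sets of these two equations are either empty or cosets $g_1H_u$ and $g_2H_v$. If both are non-empty, then $g_1^{-1}g_2$ lies outside the closed set $H_uH_v$.

We can therefore choose an open normal subgroup $K$ such that $T$ injects into $T^*=K\backslash X$, and such that no element of $F/K$ maps an arc of $T$ to the reverse of an arc of $T$. As $F/K$ has odd order, none of its orbits on ordered pairs of distinct points of $T^*$ is its own reverse. From each pair of mutually reverse orbits we select one, making sure that all arcs of $T$ are selected. This makes $T^*$ a tournament as required.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{One prime is not enough}
Let $T=\{0,1,2\}$ be the transitive tournament, and consider the partial automorphisms
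\[\varphi\colon 0\mapsto0,\ 1\mapsto 2,\qquad \psi\colon 0\mapsto 1,\ 1\mapsto 2.\]
The graph which they define on the two-element subsets of $T$ is a tree. So the hypothesis of Corollary~\ref{cor:tournament} holds, and the stabilizer $H$ of $0$ in the free group $F$ on $\varphi,\psi$ is malnormal.

The subgroup $H$ contains $\varphi$ and $\psi^{-1}\varphi^{-1}\psi^2$. It therefore surjects onto the abelianization of $F$, and hence onto every nilpotent quotient of $F$. But $\psi\notin H$. So $H$ is not closed in any pro-$p$ topology. Moreover, the element $[t,\psi]\neq 1$ of the HNN extension $F^*$ in Corollary~\ref{cor:hnn} dies in every nilpotent quotient.

On the other hand, $\varphi$ and $\psi$ extend to the permutations $z\mapsto 2z$ and $z\mapsto z+1$ of $\F_7$. These generate the group
\begin{equation}\label{equ:W}
W_{21}=\big\{z\mapsto\lambda z+\beta:\lambda\in\{1,2,4\},\ \beta\in\F_7\big\}
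\end{equation}
of order $21$. This configuration is the source of the primes $3$ and $7$ in Theorem~\ref{thm:main}; it reappears in Lemma~\ref{lem:step}.

\subsection{The hypothesis of malnormality}
Corollary~\ref{cor:tournament} applies whenever any two of the $2d$ domains and ranges have at most one vertex in common. For instance, we may order the points of any finite projective plane, and take the increasing bijections between disjoint pairs of distinct lines.

The hypothesis cannot simply be dropped from Theorem~\ref{thm:main}. The preimage of $A_4$ under an epimorphism $F\to A_5$ is a proper finitely generated subgroup which surjects onto every solvable quotient of $F$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\noindent
In subsection~\ref{sec:approx} we prove an approximation result, which starts the induction set up in subsection~\ref{sec:statement}. The inductive step takes up subsections~\ref{sec:thin} and~\ref{sec:step}, and we deduce the theorem in subsection~\ref{sec:conclusion}.

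\subsection{An approximation result}\label{sec:approx}
Let $K$ be an open subgroup of $F$, and let $\rho\colon K\to Q$ be a morphism to an arbitrary finite group. A map $g\colon F\to Q$ is \emph{admissible} if $g(\gamma x)=\rho(\gamma)g(x)$ for all $x$ and all $\gamma$ in some open subgroup of $K$. The \emph{value} of $g$ on an oriented edge $xy$ is $g(x)^{-1}g(y)$; this is a periodic function of the edge. A \emph{jump} of $g$ is an edge with non-trivial value. The problem of making jumps rare is related to a question of Ab\'ert and Elek \cite{AE12}, who compared the actions of $F$ on its profinite and pro-$p$ completions.

\begin{proposition}\label{prop:approx}
For each finite group $Q$ there is an $M$ with the following property. Given $\rho\colon K\to Q$ as above, a periodic $3$-finite set $\Lambda$ and any $L$, there is an admissible map such that the set of endpoints of its jumps is $(M,L)$-sparse and disjoint from $\Lambda$.
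\end{proposition}

\begin{proof}
Put $m=\abs{Q}$, $\mu=(2m)^{m^2}$, $M_0=2m\mu$ and $M=2M_0$.

\begin{claim}
Let $g$ be admissible, and let $\cY$ be a periodic family of pairwise disjoint finite subtrees, each containing at least $M_0$ jumps of $g$. Then there is an admissible map, all of whose jumps are jumps of $g$, which has fewer jumps than $g$ in each $Y\in\cY$.
\end{claim}

The jumps of $g$ cut each $Y\in\cY$ into \emph{regions}, which are the vertices of a tree. Choose a root of this tree and orient the jumps away from it. We can select a set $E_Y$ of $\mu$ jumps which have the same value, and whose initial regions lie at distances of equal parity from the root. The terminal regions of the edges in $E_Y$ are then distinct from each other and from the initial regions.

Let $\sigma_1,\dots,\sigma_{m^2}$ be a list of the elements of $Q$, repeated $m$ times. We construct admissible maps $g_0=g,g_1,\dots,g_{m^2}$, all of whose jumps are jumps of $g$, and non-empty sets $X_i(Y)\subseteq Q$ depending periodically on $Y$. Each element of $X_i(Y)$ will be the value of $g_i$ on at least $\mu/(2m)^i$ edges in $E_Y$. Let $X_0(Y)$ consist of the common value of $g$ on $E_Y$.

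Suppose $g_{i-1}$ is given. Choose, periodically in $Y$, a function
\[\alpha_Y\colon Y\to\{-m,\dots,m-1\}\]
which is constant on regions and zero on the initial regions of $E_Y$. Its values on the terminal regions can be prescribed freely. We arrange that for each $\delta\in X_{i-1}(Y)$ and each $r\in\{-m,\dots,m-1\}$, at least $\mu/(2m)^i$ edges $xy\in E_Y$ have value $\delta$ under $g_{i-1}$ and satisfy $\alpha_Y(y)=r$.

Let $q\geq 2m$ be a power of $3$. Let $\alpha\colon F\to\Z/q\Z$ be a function whose increment along an edge is that of $\alpha_Y$ if the edge lies in some $Y\in\cY$, and zero otherwise. These increments are periodic and $\Z/q\Z$ is a $\pi$-group, so $\alpha$ is periodic. Represent its values by $0,\dots,q-1$ and put
\[g_i(x)=g_{i-1}(x)\,\sigma_i^{\alpha(x)}.\]
This map is admissible, and its jumps are jumps of $g$. On the initial regions of $E_Y$ the function $\alpha$ has a constant value $a$. Among the integers $a-m,\dots,a+m-1$ there are $m$ consecutive ones in $\{0,\dots,q-1\}$. Hence we may take
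\[X_i(Y)=\sigma_i^{-a}X_{i-1}(Y)\langle\sigma_i\rangle.\]

The size of $X_i(Y)$ is non-decreasing in $i$. If it does not increase at step $i$, then $X_{i-1}(Y)\sigma_i=X_{i-1}(Y)$, and $X_i(Y)$ is a left translate of $X_{i-1}(Y)$. In particular, these two sets have the same stabilizer under right multiplication. The size increases at most $m-1$ times, so it is constant during one of the $m$ passes through the list of elements of $Q$. The stabilizer is then all of $Q$. So $X_{m^2}(Y)=Q$, and $g_{m^2}$ has value $1$ on some edge in $E_Y$. This proves the claim.

\medskip

The components of $B_1(\Lambda)$ are finite, so there is an admissible map which is constant on each of them. Its jumps have no endpoints in $\Lambda$. The balls of radius $ML+1$ in $\T$ fall into finitely many periodic families, each consisting of pairwise disjoint balls. We treat these families in turn, applying the claim repeatedly to those members which still contain at least $M_0$ jumps. No jumps are ever created, so after finitely many steps every such ball contains fewer than $M_0$ jumps.

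If an $L$-component of the set of endpoints now had more than $M$ elements, then $M+1$ of them would lie within distance $ML$ of one vertex. This would give more than $M_0$ jumps in one of our balls.
\end{proof}

\subsection{The inductive statement}\label{sec:statement}
We fix $N$ as in Section~\ref{sec:prelim}. Let $Q$ be the group of permutations of $\{\pm1,\dots,\pm N\}$ which commute with the change of sign, and let $M$ be the constant which Proposition~\ref{prop:approx} assigns to $Q$. It is essential that $M$ depends only on $N$.

A \emph{datum of type $(c,t,s)$} consists of a $c$-system $\cL$, a periodic $s$-finite set $\Lambda$ of vertices, and a periodic set $\cC$ of clusters. We require that the hulls of these clusters lie in $\Lambda$, and that every vertex lies in the hulls of at most $t$ of them. A \emph{$(j,k,L)$-solution} of the datum is a portion $R$ of $\cL$ such that
\begin{itemize}
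\item every boundary edge of $R$ lies in more than $j$ strands;
\item $\partial R$ is $(M,L)$-sparse and disjoint from $\Lambda$;
\item for each $C\in\cC$, both $C\cap R$ and $C\setminus R$ have at least $\fl{\abs{C}/k}$ elements.
\end{itemize}
The solution is \emph{clean} if, for each $L$-component $E$ of $\partial R$, all flags of $R$ at vertices of $E$ belong to a single strand. All these conditions persist when $L$ is decreased. For $j\geq0$ we consider the following statements.
\begin{itemize}
\item[$(P_j)$] For all $c,t$ there are $k,s$ such that every datum of type $(c,t,s)$ has a $(j,k,L)$-solution for every $L$.
\item[$(P_j^*)$] The same holds with clean solutions.
\end{itemize}
We shall prove $(P_0)$ and the implications $(P_j)\Rightarrow(P_j^*)\Rightarrow(P_{j+1})$.

\begin{lemma}\label{lem:base}
The statement $(P_0)$ holds.
\end{lemma}

\begin{proof}
We take $s=3$ and $k=4N^2t$. Given a datum, call the components of $\Lambda$ and the single vertices outside $\Lambda$ \emph{cells}.

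For each cell, label the strands meeting it by $1,\dots,N$ so that intersecting strands get different labels. This can be done greedily, in order of distance from a root, because an earlier strand which meets $\ell$ contains the vertex of $\ell$ nearest to the root. Next apply Lemma~\ref{lem:private} to the clusters whose hull lies in the cell. At least $\fl{\abs{C}/2N^2t}$ private strands of such a cluster $C$ have a common label $i_C$. We can therefore attach signs to all labels so that each of $i_C$ and $-i_C$ occurs on at least $\fl{\abs{C}/k}$ strands of $C$.

Make these choices periodically, and let $f(\ell,x)$ be the signed label of $\ell$ for the cell containing $x$. The labels at any vertex have distinct absolute values, so Lemma~\ref{lem:gauge} applies with $W=Q$ and $D=\emptyset$. It yields $\rho$ and $u$. Let $g$ be the admissible map given by Proposition~\ref{prop:approx} for $\rho$, $\Lambda$ and $L$. Then $x\mapsto g(x)^{-1}u(x)$ is periodic, so
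\[R=\big\{(\ell,x):g(x)^{-1}u(x)f(\ell,x)>0\big\}\]
is a portion. Its boundary edges are jumps of $g$, and they lie in at least one strand. On each cell $g^{-1}u$ is a constant element of $Q$, and this element makes exactly one of $i_C$ and $-i_C$ positive. So $R$ is a $(0,k,L)$-solution.
\end{proof}

\subsection{Thinning out a system}\label{sec:thin}
The next proposition is the heart of the proof.

\begin{proposition}\label{prop:thin}
Assume $(P_j)$. For all $c,t$ there are $k^*$, $n$ and $s^*\geq n$ such that every datum of type $(c,t,s^*)$ has, for every $L$, a $(j,k^*,L)$-solution $S$ with the following properties:
\begin{enumerate}
\item $\partial S$ is disjoint from $B_n(\Lambda)$;
\item the set $Z(S)$ of vertices carrying at least two flags of $S$ contains no path with $n$ vertices.
\end{enumerate}
If $(P_j^*)$ holds, then we can achieve in addition:
\begin{enumerate}
\setcounter{enumi}{2}
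\item for each $L$-component $E$ of $\partial S$, only one strand is broken by $S$ at edges with endpoints in $E$;
\item if a boundary edge $xy$ of $S$ lies in exactly $j+1$ strands, then the $j$ strands not broken there have their flags at $x$ and $y$ in $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $c'=(MN)^2c$. Let $k,s$ be the constants given by $(P_j)$, respectively $(P_j^*)$, for $c'$ and $t+1$. Set
\[n=k^2c',\qquad s^*=2s+3n.\]
Choose an open normal subgroup whose non-trivial elements move every vertex by more than $s+2n$. It has finitely many orbits on the paths with $n$ vertices, and distinct paths in one orbit are at distance greater than $s$. Let $\cO_1,\dots,\cO_b$ be a list in which each of these orbits appears $nN$ times, and put $k^*=k^b$. None of these constants depends on the datum or on $L$.

Now let $(\cL,\Lambda,\cC)$ be a datum of type $(c,t,s^*)$. We may assume $L\geq n+2Mc$. We construct portions $S_0\supseteq\dots\supseteq S_b$ of $\cL$ and periodic sets $A_0\subseteq\dots\subseteq A_b$ of vertices such that
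\begin{equation}\label{equ:inv}
\begin{gathered}
\text{$A_i$ is $(M,L)$-sparse and disjoint from $B_n(\Lambda)$,}\\
\text{and $\Lambda\cup B_L(A_i)$ is $s^*$-finite.}
\end{gathered}
\end{equation}
We begin with the set $S_0$ of all flags and with $A_0=\emptyset$.

\medskip\noindent
\emph{The $i$-th step.} Let $\cL_i$ be the set of $A_{i-1}$-classes of pieces of $S_{i-1}$. By Lemma~\ref{lem:ties}(3) this is a $c'$-system. Each flag of $S_{i-1}$ determines a flag of $\cL_i$ at the same vertex, which we call its \emph{image}. Every flag of $\cL_i$ is an image. We use clusters of two kinds in $\cL_i$.

First, for $C\in\cC$ we take the image of $C\cap S_{i-1}$, if this is non-empty. The hull of $C$ is at distance greater than $n\geq Mc$ from $A_{i-1}$. So by Lemma~\ref{lem:ties}(1), distinct flags of $C\cap S_{i-1}$ belong to distinct classes.

Second, let $P\in\cO_i$ be a path contained in $Z(S_{i-1})$. Each of its $n=(kMN)^2c$ vertices lies in two pieces of $S_{i-1}$, and two pieces share at most $c$ of these vertices. So at least $kMN$ pieces meet $P$. By Lemma~\ref{lem:ties}(2) they belong to at least $k$ classes. We choose, periodically in $P$, a cluster of $k$ flags of $\cL_i$ at vertices of $P$.

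Every vertex lies in the hulls of at most $t+1$ of these clusters, and the hulls lie in
\[\Lambda_i=B_n(\Lambda)\cup B_L(A_{i-1})\cup\bigcup_{P\in\cO_i}P.\]
By \eqref{equ:inv} the union of the first two sets is $(n+2s)$-finite. So $\Lambda_i$ is $s$-finite by Lemma~\ref{lem:union}, and we have a datum of type $(c',t+1,s)$.

Let $a$ bound the diameters of the $s^*$-components of $\Lambda\cup B_L(A_{i-1})$. Let $R_i$ be a $(j,k,a+2s^*+2L)$-solution of the new datum, chosen to be clean if $(P_j^*)$ holds. We obtain $S_i$ from $S_{i-1}$ by removing all flags whose image lies in $R_i$, and we put $A_i=A_{i-1}\cup\partial R_i$.

The set $\partial R_i$ avoids $B_n(\Lambda)$ and is at distance greater than $L$ from $A_{i-1}$. This gives the first line of \eqref{equ:inv}. The set $B_L(\partial R_i)$ is $(a+2s^*)$-finite, so Lemma~\ref{lem:union} gives the second line. This completes the $i$-th step.

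\medskip\noindent
\emph{The portion $S=S_b$ is a solution satisfying \textup{(1)} and \textup{(2)}.} Suppose that $S$ breaks a strand $\ell$ at an edge $e$, and let $i$ be the step at which one of the two flags of $\ell$ at the endpoints of $e$ was removed. Both flags belonged to the same piece of $S_{i-1}$, so $e$ is a boundary edge of $R_i$. Hence $e$ lies in more than $j$ classes. It follows that
\begin{equation}\label{equ:full}
\text{more than $j$ strands of $\cL$ have both of their flags on $e$ in $S_{i-1}$.}
\end{equation}
We also see that $\partial S\subseteq A_b$. So $\partial S$ is $(M,L)$-sparse and (1) holds.

For $C\in\cC$ we have $\abs{C\cap S_i}\geq\fl{\abs{C\cap S_{i-1}}/k}$ for all $i$, and $\abs{C\setminus S_1}\geq\fl{\abs{C}/k}$. Thus $S$ is a $(j,k^*,L)$-solution.

Suppose that a path $P$ with $n$ vertices lies in $Z(S)$. Then it lies in every $Z(S_i)$. At each of the $nN$ steps with $P\in\cO_i$, some flag at a vertex of $P$ was therefore removed. There were at most $nN$ such flags, so none is left, a contradiction. This proves (2).

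\medskip\noindent
\emph{Properties \textup{(3)} and \textup{(4)}.} Assume that the $R_i$ are clean. The sets $\partial R_i$ are at distance greater than $L$ from each other. So an $L$-component $E$ of $\partial S$ lies in an $L$-component $E'$ of a single $\partial R_i$, and all breaks of $S$ at edges with endpoints in $E$ were created at step $i$.

The flags of $R_i$ at vertices of $E'$ belong to one class. The hull of $E'$ lies within distance $L/2$ of $E'$, hence at distance greater than $L/2\geq Mc$ from $A_{i-1}$. By Lemma~\ref{lem:ties}(1) only one piece in that class meets this hull. So all flags at vertices of $E'$ which were removed at step $i$ belong to a single strand $\ell$. This proves (3).

Finally, suppose that $S$ breaks $\ell$ at an edge $xy$ with $x,y\in E$ which lies in exactly $j+1$ strands, say with $(\ell,x)\in S$. Let $\ell'\neq\ell$ be a strand containing $xy$. By \eqref{equ:full} and the preceding paragraph, $(\ell',x)$ and $(\ell',y)$ belong to $S_i$. Suppose they belong to $S_{h-1}$ for some $h>i$. Since $x\in A_{h-1}$, the flags $(\ell,x)$ and $(\ell',x)$ have the same image in $\cL_h$. The former is never removed, so $(\ell',x)\in S_h$. Since $x\notin\partial R_h$, also $(\ell',y)\in S_h$. By induction on $h$ we obtain (4).
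\end{proof}

\subsection{The inductive step}\label{sec:step}
In both of the following lemmas we color the flags using a thinned-out solution, and then apply Lemma~\ref{lem:gauge}.

\begin{lemma}\label{lem:clean}
$(P_j)$ implies $(P_j^*)$.
\end{lemma}

\begin{proof}
Given $c,t$, take $k^*,n,s^*$ from Proposition~\ref{prop:thin}. Let $q\geq MN$ be a power of $3$, and put $k=4Ntqk^*$. Consider a datum of type $(c,t,s^*)$ and any $L$. Choose $a$ such that the $n$-components of $\Lambda$ have diameter at most $a-2n\geq 0$. Put $L'=a+2L+2$, and let $S$ be a $(j,k^*,L')$-solution as in Proposition~\ref{prop:thin}.

By property (2), the components of $Z(S)\cup\Lambda$ have diameter at most $a$. Call the components of $Z(S)\cup\Lambda\cup B_L(\partial S)$ \emph{cells}. They are finite by Lemma~\ref{lem:union}. The vertices of $\partial S$ in one cell lie in one $L'$-component of $\partial S$, so there are at most $M$ of them.

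For each cell we color the pieces of $S$ meeting it by elements of $\Z/q\Z$. At most $MN\leq q$ of these pieces contain a vertex of $\partial S$ in the cell, and we give them distinct colors. Then we apply Lemma~\ref{lem:private}, in the system of pieces, to the non-empty sets $C\cap S$ with $C\in\cC$ whose hull lies in the cell. On those private pieces of $C\cap S$ which are not yet colored we distribute the $q$ colors evenly. Each color then occurs at least $\fl{\abs{C}/k}$ times in $C\cap S$. The other pieces are colored arbitrarily.

These choices, made periodically, define a map $f$ on the flags of $S$ at vertices in cells. We put $f=0$ elsewhere. An edge not contained in a cell has an endpoint outside $Z(S)$, so it lies in at most one piece. Hence Lemma~\ref{lem:gauge} applies to the system of pieces, with $D=\emptyset$ and with $\Z/q\Z$ acting on itself by translations. We obtain a periodic coloring of the pieces which on each cell differs from $f$ by a translation.

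Let $R\subseteq S$ consist of the flags of the pieces of color $0$. Every boundary edge of $R$ is a boundary edge of $S$, and $R$ is a $(j,k,L)$-solution. An $L$-component of $\partial R$ lies in one cell. The pieces meeting it have distinct colors, so only one of them belongs to $R$. Thus $R$ is clean.
\end{proof}

\begin{lemma}\label{lem:step}
$(P_j^*)$ implies $(P_{j+1})$.
\end{lemma}

\begin{proof}
Given $c,t$, take $k^*,n,s^*$ from Proposition~\ref{prop:thin}, and put $k=6Ntk^*$. Consider a datum of type $(c,t,s^*)$ and any $L\geq n$. Let $S$ be a $(j,k^*,L)$-solution with properties (1)--(4). Let $D$ be the set of boundary edges of $S$ which lie in more than $j+1$ strands.

This time the \emph{cells} are the components of $Z(S)\cup\Lambda\cup\partial S$. By (1) and (2) no cell meets both $\Lambda$ and $\partial S$, and a cell meets either of these sets in at most one $n$-component. In particular, cells are finite. We define a periodic map $f$ from the flags of $\cL$ to $\F_7$ by the following rules.
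\begin{itemize}
\item Flags outside $S$ get the value $0$.
\item In a cell meeting $\partial S$, exactly one strand is broken, by (3). Its flags in $S$ at vertices of this cell get the value $1$.
\item In a cell meeting $\Lambda$, the flags of $S$ get values in $\{1,2,4\}$ depending only on their strand and on the cell. By Lemma~\ref{lem:private} we can arrange that each of these three values occurs at least $\fl{\abs{C}/k}$ times in $C\cap S$, for each $C\in\cC$ whose hull lies in the cell.
\item All remaining flags of $S$ get the value $2$.
\end{itemize}

We check the hypothesis of Lemma~\ref{lem:gauge} for the group $W_{21}$ from \eqref{equ:W}. Let $xy\notin D$ be an edge. There are three cases.

If $xy$ lies in a cell and is not a boundary edge of $S$, then $f(\ell,x)=f(\ell,y)$ for all strands $\ell$ containing it.

If $xy$ does not lie in a cell, then it is not a boundary edge, and it has an endpoint outside $Z(S)$. So at most one strand through $xy$ has its flags there in $S$. This strand has values in $\{1,2,4\}$ at both ends, and all others have the value $0$ at both ends. A map $z\mapsto\lambda z$ in $W_{21}$ then matches the two sides.

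If $xy$ is a boundary edge, then it lies in exactly $j+1$ strands. The broken strand has the value $0$ at one end and $1$ at the other. By (4), all other strands through $xy$ have the value $2$ at both ends. The element $z\mapsto 4z+1$ of $W_{21}$ sends $0$ to $1$ and fixes $2$, as required.

Since $W_{21}$ is a $\pi$-group, Lemma~\ref{lem:gauge} gives a periodic map $u\colon F\to W_{21}$. Put
\[R=\big\{(\ell,x):u(x)f(\ell,x)\in\{0,1,2\}\big\}.\]
All boundary edges of this portion lie in $D$.

Let $C\in\cC$. The map $f$ takes each of the values $0,1,2,4$ at least $\fl{\abs{C}/k}$ times on $C$, and $u$ is constant on the hull of $C$. An element of $W_{21}$ maps $\{0,1,2,4\}$ to one of its translates. Such a translate has four elements, so it is not contained in $\{0,1,2\}$. Nor is it disjoint from $\{0,1,2\}$, because $\{0,1,2\}$ is not a translate of $\{3,5,6\}$. Hence $R$ is a $(j+1,k,L)$-solution.
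\end{proof}

\subsection{The conclusion of the proof of Theorem~\ref{thm:main}}\label{sec:conclusion}
Let $H$ be a finitely generated malnormal subgroup of $F$. Choose an $H$-invariant subtree $\T_H$ containing $1$ such that $H\backslash\T_H$ is finite, and let $N$ be the number of vertices of this quotient. Let $\cL=F/H$, where the strand $gH$ has the underlying subtree $g\T_H$. Every vertex lies in $N$ strands.

Suppose that two strands $gH$ and $g'H$ share more than $N^2$ vertices. Then they share distinct vertices $x,y$ with $Hg^{-1}x=Hg^{-1}y$ and $Hg'^{-1}x=Hg'^{-1}y$. So
\[1\neq yx^{-1}\in gHg^{-1}\cap g'Hg'^{-1},\]
and malnormality gives $gH=g'H$. Thus $\cL$ is an $N^2$-system.

By Lemmas~\ref{lem:base}, \ref{lem:clean} and~\ref{lem:step}, the statement $(P_N)$ holds. Let $k,s$ be the constants it provides for $c=N^2$ and $t=1$.

Suppose that $H$ differs from its closure $\overline H$. A proper malnormal subgroup of a torsion-free group has infinite index. So there are $g_1,\dots,g_k\in\overline H$ such that the cosets $g_iH$ are distinct. Then
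\[C=\{(g_1H,g_1),\dots,(g_kH,g_k)\}\]
is a cluster. Choose an open subgroup such that the translates of the hull of $C$ by its elements are pairwise at distance greater than $s$. Let $\cC$ be the orbit of $C$ under this subgroup, and let $\Lambda$ be the union of the hulls. This is a datum of type $(N^2,1,s)$, so it has an $(N,k,1)$-solution $R$.

No edge lies in more than $N$ strands, so $R$ has no boundary edges. Hence $R$ contains either all or none of the flags of each strand. Moreover, $R$ is invariant under some open normal subgroup $K$. Since $g_i\in\overline H\subseteq KH$, the strands $g_iH$ lie in a single $K$-orbit. So $C$ is either contained in $R$ or disjoint from $R$. But both $C\cap R$ and $C\setminus R$ have at least $\fl{k/k}=1$ element. This contradiction shows that $H$ is closed in the pro-$\{3,7\}$ topology.

The last sentence of the theorem follows, since $\{3,7\}$-groups have odd order and are solvable by Burnside's theorem. \qed

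\end{document}
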